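\documentclass[10pt]{amsart}
\usepackage[letterpaper,top=3.25cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}

\title[Compact non-K\"ahler solitons by perturbation]
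{Compact non-K\"ahler shrinking Ricci solitons by perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 53C25}
\keywords{Ricci soliton, cohomogeneity one, circle bundle, implicit function theorem}

\begin{document}

\begin{abstract}
Buttsworth and Wood gave a computer-assisted proof that
$\SU(3)\times_{\mathsf T^2}\CP^1$ carries a gradient shrinking Ricci soliton
which is non-Einstein, nowhere locally K\"ahler and locally irreducible.
We give a short proof, with no numerical input, that compact simply-connected
solitons with these properties exist. There are infinitely many in every odd
dimension $n\ge7$. This falls short of a new proof of their theorem: on their
eight-manifold, our solitons have a small cone angle along the two singular
orbits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

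A \emph{gradient Ricci soliton} is a Riemannian metric $g$, together with a
function $u$ called the \emph{potential}, such that
\begin{equation}\label{eq:soliton}
  \Ric_g+\Hess_g u=\lambda g
\end{equation}
for a constant $\lambda$. It is \emph{shrinking} when $\lambda>0$. Shrinking
solitons generate self-similar Ricci flows, and they arise as blow-up limits
at singularities of the flow.

The classical compact non-Einstein examples are K\"ahler
\cite{Koiso,Cao,DancerWang}. Call a metric \emph{nowhere locally K\"ahler} if
it has no parallel orthogonal complex structure on any nonempty open set, and
\emph{locally irreducible} if it is not a nontrivial Riemannian product on any
nonempty open set. A question of Tian and Cao
\cite[Question~9.1]{Derdzinski} asks for a compact non-Einstein soliton with
both properties. Buttsworth and Wood \cite{ButtsworthWood} answered it by
proving that there is such a soliton on
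\[
  M=\SU(3)\times_{\mathsf T^2}\CP^1,
\]
where $\diag(\zeta_1,\zeta_2,\zeta_3)\in\mathsf T^2$ rotates $\CP^1$ by
$\zeta_3/\zeta_1$. Their proof locates a zero of a seven-dimensional matching
map by validated numerical integration. We prove the following without a
computer.

\begin{maintheorem}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item In every odd dimension $n\ge7$ there are infinitely many pairwise
non-homothetic smooth compact simply-connected gradient shrinking Ricci
solitons which are non-Einstein, nowhere locally K\"ahler and locally
irreducible. For $n=7$ they can all be taken on
$(\CP^2\#\overline{\CP}{}^2)\times S^3$.
\item For every sufficiently small $\eps>0$, the manifold $M$ carries an
$\SU(3)\times S^1$-invariant gradient shrinking Ricci soliton with cone angle
$2\pi\eps$ along its two singular orbits. Away from these orbits it is smooth,
non-Einstein, nowhere locally K\"ahler and locally irreducible.
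\end{enumerate}
\end{maintheorem}

\emph{We do not recover the theorem of \cite{ButtsworthWood} at full strength.}
That would require part (ii) with $\eps=1$, and our argument does not reach
this value. Part (i) gives an independent answer to the question of Tian and
Cao, but on other manifolds, where the dimension alone excludes a K\"ahler
structure. For the smooth soliton on $M$, the computer-assisted proof remains
the only one we know.

Our metrics live on $S^2$-bundles and have cohomogeneity one. This setting
goes back to the Einstein metrics of Page \cite{Page} and B\'erard-Bergery
\cite{BerardBergery}, and we use the momentum coordinate familiar from the
work of Koiso and Sakane \cite{KoisoSakane}. From \cite{ButtsworthWood} we take
the ansatz on $M$, and with it the idea of seeking solitons whose horizontal
metric is far from K\"ahler. The bases in part (i) are the Einstein circle
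bundles of Wang and Ziller \cite{WangZiller}. The metrics over them have an
off-diagonal term, as do the Einstein metrics of Hashimoto, Sakaguchi and Yasui
\cite{HSY} and Chen \cite{Chen}.

Infinitesimal deformations of solitons and their obstructions were studied by
Podest\`a and Spiro \cite{PodestaSpiro} and Kr\"oncke \cite{Kroncke}. Closest
to our argument is the work of Sun and Zhu \cite{SunZhu} on Einstein products
$S^2\times B$. These have infinitesimal deformations coming from the first
eigenfunctions of $S^2$, and for a class of factors $B$ an obstruction at third
order makes the product rigid.

We twist the product $S^2\times B$ by a connection whose curvature has size
$\eps$. If $\beta$ is the amplitude of the infinitesimal deformation, the
twisting changes the leading term of the obstruction from a multiple of
$\beta^3$ to a multiple of
\[
  \beta(\beta^2-\sigma_0^2\eps^2),\qquad \sigma_0>0.
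\]
The positive root gives the soliton. Integrality of the Euler class normally
prevents $\eps$ from being small, and this is why a cone angle appears on $M$.
The Wang--Ziller manifolds, however, form sequences that collapse while their
local geometry converges. Along such a sequence an integral class can have
arbitrarily small curvature.

The proof has three steps. We first replace $\lambda$ in \eqref{eq:soliton} by
$\lambda+\nu x$, where $x$ is the height function on $S^2$, and solve the
resulting equation by the implicit function theorem. This is a
Lyapunov--Schmidt reduction, and its solutions are Ricci almost solitons in the
sense of \cite{PRRS}. Next, the Bianchi identity gives an exact formula for
$\nu$, in the spirit of the Kazdan--Warner identity \cite{KazdanWarner}. It
determines the cubic term of $\nu$ from the first-order terms of the solution.
Finally, the intermediate value theorem gives a solution with $\nu=0$.

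\subsection*{AI disclosure}
This manuscript was written by an AI model. No step of the proof relies on
machine computation.

\section{Geometric preliminaries}\label{sec:geometry}

We describe two families of circle bundles, one for each part of the Main
Theorem. We then introduce the metrics on the associated sphere bundles and
compute their Ricci curvature.

\subsection{The two families of circle bundles}

In each case $P\to B$ is a homogeneous principal circle bundle, and
$\vartheta$ is a constant multiple of an invariant connection form. The bundle
$TB$ is a sum of invariant subbundles of ranks $d_i$, with fixed invariant
metrics $g_i$. The Ricci endomorphism of $\sum_ie^{z_i}g_i$ acts on the $i$th
summand by a scalar $r_i(z)$. The summands $i=1,2$ are Hermitian, with
fundamental forms $\omega_i$.

\smallskip
\noindent\emph{Case I.}
Fix an integer $m\ge1$ and let $P=S^3\times S^{2m+1}$. Let $g_1,g_2$ be the
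Fubini--Study metrics on $\CP^1$ and $\CP^m$ with Einstein constant $1$. Let
$\eta_1,\eta_2$ be the Hopf connection forms multiplied by $2$ and $m+1$,
respectively, so that $d\eta_i=\omega_i$. For an integer $k\ge1$, let $S^1$ act
on the two spheres with weights $2(m+1)k+1$ and $4k$. These are coprime, so the
action is free. Put $B=P/S^1$ and
\[
  \eps=\frac1{4(m+1)k},\qquad
  \vartheta=\eps\eta_2,\qquad
  \alpha=\eta_1-(1+2\eps)\eta_2 .
\]
The generator $V$ of the action has $\eta_1(V)=\eps^{-1}+2$ and
$\eta_2(V)=\eps^{-1}$. Hence $\vartheta$ is a connection form and $\alpha$
descends to $B$. Set $g_0=\alpha^2$, so that $(d_0,d_1,d_2)=(1,2,2m)$. We have
\begin{equation}\label{eq:ab}
  d\alpha=a_1\omega_1+a_2\omega_2,\qquad
  d\vartheta=b_1\omega_1+b_2\omega_2,
\end{equation}
with $(a_1,a_2)=(1,-1-2\eps)$ and $(b_1,b_2)=(0,\eps)$. Since $B$ is itself a
circle bundle over $\CP^1\times\CP^m$, O'Neill's formulas
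\cite[Chapter~9]{Besse} give
\begin{equation}\label{eq:ricci-I}
  r_0=\frac14\sum_{i=1}^2d_ia_i^2e^{z_0-2z_i},\qquad
  r_i=e^{-z_i}-\frac12a_i^2e^{z_0-2z_i}\quad(i=1,2).
\end{equation}

\smallskip
\noindent\emph{Case II.}
Let $B=\SU(3)/\mathsf T^2$, and let $P$ be the circle bundle defined by the
character $\zeta_3/\zeta_1$. The twistor fibration $B\to\CP^2$ splits $TB$ into
vertical and horizontal parts, with $(d_1,d_2)=(2,4)$. Let $g_1$ and $g_2$ be
the restrictions to them of $-\frac13$ and $-\frac16$ times the Killing form.
Then $g_1+g_2$ is the standard K\"ahler--Einstein metric, with constant $2$.
The fibres are totally geodesic with curvature $1$, and the base has Einstein
constant $3$. The formulas for the canonical variation \cite[9.70]{Besse}
therefore give
\begin{equation}\label{eq:ricci-II}
  r_1=e^{-z_1}+e^{z_1-2z_2},\qquad r_2=3e^{-z_2}-e^{z_1-2z_2}.
\end{equation}
The character $\zeta_3/\zeta_1$ defines a square root of the canonical bundle.
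With a suitable orientation of the fibre, the invariant connection form
$\theta$ thus satisfies $d\theta=\omega_1+\omega_2$. For any $\eps>0$, put
$\vartheta=\eps\theta$ and $\alpha=0$. Then \eqref{eq:ab} holds with $a_i=0$
and $b_i=\eps$. There is no summand with index $0$ in this case.

\smallskip
In both cases the expressions $a_i$, $b_i$ and $r_i$ make sense for every real
$\eps$ and depend smoothly on it. Write $\one=(1,\ldots,1)$.

\begin{lemma}\label{lem:base}
For $\eps=0$ there is a point $\bar z$ with $r_i(\bar z)=1$ for all $i$, at
which the matrix $A=(\partial r_i/\partial z_j)$ has distinct real eigenvalues.
One of them is $-1$, with eigenvector $\one$. The others are nonzero and
greater than $-1$.
\end{lemma}

\begin{proof}
In Case I, put $\tau=1/(m+1)$ and take $e^{-\bar z_1}=e^{-\bar z_2}=1+\tau$ and
$e^{\bar z_0-2\bar z_1}=2\tau$. In Case II, take $e^{\bar z_1}=5/4$ and
$e^{\bar z_2}=5/2$. Then $r_i(\bar z)=1$, and the two matrices are
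\[
  \begin{pmatrix}1&-2\tau&-2m\tau\\-\tau&\tau-1&0\\-\tau&0&\tau-1\end{pmatrix}
  \qquad\text{and}\qquad
  -\frac15\begin{pmatrix}3&2\\1&4\end{pmatrix}.
\]
Both send $\one$ to $-\one$. The first has the eigenvector $(0,m,-1)$, with
eigenvalue $\tau-1$. Taking traces, the remaining eigenvalues are $1+\tau$ and
$-2/5$, respectively.
\end{proof}

\subsection{Invariant metrics and smoothness at the singular orbits}

Let $\mathcal M=P\times_{S^1}S^2$. Its dimension is $n=2+\sum_id_i$, and in
Case II it is $M$. The height function of $S^2$ defines
$x:\mathcal M\to[-1,1]$, and the singular orbits are the sets $x=\pm1$. On
their complement $(-1,1)\times P$ we consider
\begin{equation}\label{eq:metric}
  g=\frac{dx^2}{\Theta}+\Theta\,(\vartheta+f\alpha)^2+\sum_ie^{z_i}g_i .
\end{equation}
Here $\Theta$, $f$ and $z_i$ are functions of $x$, with $f=0$ in Case II.
Primes denote derivatives in $x$. We require
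\begin{equation}\label{eq:boundary}
  \Theta>0\ \text{ on }(-1,1),\qquad \Theta(\pm1)=0,\qquad \Theta'(\pm1)=\mp2 .
\end{equation}

\begin{proposition}\label{prop:smooth}
Suppose that $\Theta,f,z_i$ are smooth on $[-1,1]$ and that
\eqref{eq:boundary} holds. In Case~I, $g$ extends to a smooth metric on
$\mathcal M$. In Case~II, it has cone angle $2\pi\eps$ along both singular
orbits.
\end{proposition}

\begin{proof}
Consider Case I. The choice $\Theta=1-x^2$, $f=z_i=0$ gives a smooth connection
metric $g^\circ$ with round fibres. The function $x$ and the one-form
$\gamma=(1-x^2)\vartheta$ are smooth on $\mathcal M$. By \eqref{eq:boundary},
$\Theta-(1-x^2)$ is $(1-x^2)^2$ times a smooth function. It follows that
$g-g^\circ$ is a combination of $dx^2$, $\gamma^2$, $\gamma\alpha$ and the
$g_i$, with coefficients smooth in $x$. Since $dx$ and $\gamma$ vanish on the
singular orbits, $g$ is positive definite there.

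In Case II, let $\varphi$ be the fibre angle in a local trivialisation of $P$.
The same argument shows that $g$ is smooth if the angle $\eps\varphi$ is given
period $2\pi$. Its actual period is $2\pi\eps$, and this is what we mean by
cone angle $2\pi\eps$.
\end{proof}

\subsection{Ricci curvature}

Put $c_i=b_i+fa_i$ for $i=1,2$, and $c_0=0$. Define
\[
  q_0=\tfrac12\Theta f'^2e^{-z_0},\qquad
  q_i=\tfrac12c_i^2e^{-2z_i}\quad(i=1,2),\qquad
  q=q_0+\tfrac12(d_1q_1+d_2q_2),
\]
where $q_0=0$ in Case II. Given a potential $u(x)$, set
\begin{equation}\label{eq:w}
  w=\frac12\sum_id_iz_i-u .
\end{equation}
The weighted Laplacian $\Delta_u=\Delta-\nabla u\cdot\nabla$ acts on functions
of $x$ by $\Delta_uv=e^{-w}(e^w\Theta v')'$.

\begin{proposition}\label{prop:equations}
Let $\Lambda$ be a function of $x$. Then $\Ric_g+\Hess_gu=\Lambda g$ if and
only if
\begin{align}
  w''+\tfrac14\textstyle\sum_id_iz_i'^2+q+q_0&=0,\label{eq:E1}\\
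  \Theta''+w'\Theta'-2\Theta q+2\Lambda&=0,\label{eq:E2}\\
  (\Theta z_i')'+\Theta w'z_i'-2r_i+2\Theta q_i+2\Lambda&=0
     \qquad\text{for all }i,\label{eq:E3}\\
  (\Theta f')'+(\Theta'+\Theta w'-\Theta z_0')f'
     -\tfrac12\textstyle\sum_{i=1}^2d_ia_ic_ie^{z_0-2z_i}&=0.\label{eq:E4}
\end{align}
The last equation is omitted in Case II.
\end{proposition}

\begin{proof}
Put $\phi=\sqrt\Theta$. The metric $g$ submerses onto
$\bar g=dx^2/\Theta+\sum_ie^{z_i}g_i$ on $(-1,1)\times B$, with curvature form
\[
  \Omega=d(\vartheta+f\alpha)=f'\,dx\wedge\alpha+c_1\omega_1+c_2\omega_2,
  \qquad |\Omega|^2=2q .
\]
Let $U$ be the unit vertical field, let $X,Y$ be horizontal, and write
$T=\Ric_g+\Hess_gu$. For one-dimensional fibres, O'Neill's formulas read
\begin{align*}
  T(X,Y)&=\bigl(\Ric_{\bar g}+\Hess_{\bar g}u-\phi^{-1}\Hess_{\bar g}\phi\bigr)(X,Y)
          -\tfrac12\Theta\langle\iota_X\Omega,\iota_Y\Omega\rangle,\\
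  T(U,U)&=-\Delta_u\log\phi+\tfrac12\Theta|\Omega|^2,\\
  T(U,X)&=\tfrac12e^u\phi^{-2}\,d^*(e^{-u}\phi^3\Omega)(X).
\end{align*}
Let $N=\phi\,\partial_x$, and use a dot for differentiation along $N$. Put
$L=\dot\phi/\phi$, $L_i=\dot z_i/2$ and $\xi=L+\dot w$. By the Gauss and
Riccati equations for the slices $\{x\}\times B$, the diagonal entries of $T$
on $N$, on $U$ and on the $i$th summand are, respectively,
\[
  -\dot\xi-L^2-\sum_id_iL_i^2-\Theta q_0,\qquad
  -\dot L-\xi L+\Theta q,\qquad
  r_i-\dot L_i-\xi L_i-\Theta q_i .
\]
Setting the second and third equal to $\Lambda$ gives \eqref{eq:E2} and
\eqref{eq:E3}. Since $\ddot w-L\dot w=\Theta w''$, the second minus the first
is $\Theta$ times the left side of \eqref{eq:E1}.

Every invariant one-form on $B$ is a multiple of $\alpha$. The only possible
off-diagonal entries are therefore $T(N,R)$, $T(U,N)$ and $T(U,R)$, where $R$
is the Killing field spanning the summand $i=0$. If $S$ is the shape operator
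of a slice, then $SR=L_0R$, and the Codazzi equation gives
$T(N,R)=\operatorname{div}(SR)-\langle S,\nabla R\rangle=0$.

For the other two entries, pair $d^*(e^{-u}\phi^3\Omega)$ with $v\,dx$ and with
$v\alpha$, where $v(x)$ has compact support. The first form is closed, so
$T(U,N)=0$. The second pairing is a nonzero constant multiple of
\[
  \int_{-1}^1e^w\Theta\Bigl(\Theta e^{-z_0}f'v'
      +\tfrac12v\sum_{i=1}^2d_ia_ic_ie^{-2z_i}\Bigr)dx .
\]
This vanishes for all $v$ exactly when \eqref{eq:E4} holds.
\end{proof}

\section{The singular boundary value problem}\label{sec:bvp}

The system \eqref{eq:E1}--\eqref{eq:E4} degenerates at $x=\pm1$. We choose a
function space adapted to this, and then derive the identity that detects when
$\Lambda$ is constant.

\subsection{Function spaces and regularity}

All function spaces are taken over $[-1,1]$. Let
\[
  \mathcal X=\{v\in C^1:(1-x^2)v'\in C^1\},\qquad
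  \|v\|_{\mathcal X}=\|v\|_{C^1}+\|(1-x^2)v'\|_{C^1}.
\]
For $l=1,2$, define a bounded operator $D_l:\mathcal X\to C^0$ by
\[
  D_lv=\bigl((1-x^2)v'\bigr)'-2(l-1)xv'
      =(1-x^2)^{1-l}\bigl((1-x^2)^lv'\bigr)' .
\]

\begin{lemma}\label{lem:legendre}
Both operators are Fredholm of index zero. The eigenvalues of $D_1$ are
$-j(j+1)$ for integers $j\ge0$, and the eigenspace for $-2$ is spanned by $x$.
The operator $D_2-2$ is injective.
\end{lemma}

\begin{proof}
If $D_lv=F$, then
\begin{equation}\label{eq:green}
  v'(x)=(1-x^2)^{-l}\int_{-1}^x(1-t^2)^{l-1}F(t)\,dt,
  \qquad \int_{-1}^1(1-t^2)^{l-1}F(t)\,dt=0 .
\end{equation}
Conversely, when $F$ satisfies the second condition, the first formula defines
an element of $\mathcal X$ up to a constant. So the kernel and cokernel are
one-dimensional. The operator $D_1$ is symmetric in $L^2$, and the Legendre
polynomials form a complete system of eigenfunctions. Finally, $D_2v=2v$
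implies $-\int(1-x^2)^2v'^2=2\int(1-x^2)v^2$, so $v=0$.
\end{proof}

\begin{lemma}\label{lem:regularity}
Let $\Theta,w\in C^2$ and $z_i,f\in\mathcal X$ satisfy \eqref{eq:boundary} and
\eqref{eq:E1}--\eqref{eq:E4}, with $\Lambda$ affine. Then these functions are
smooth on $[-1,1]$ and real analytic on $(-1,1)$.
\end{lemma}

\begin{proof}
In the interior the system is a regular analytic ODE. Suppose that
$z_i,f\in C^j$ and $\Theta,w\in C^{j+1}$ for some $j\ge1$. Then
$\Theta/(1-x^2)$ is a positive $C^j$ function. Equation \eqref{eq:E4} says that
$(e^{w-z_0}\Theta^2f')'$ is $1-x^2$ times a $C^j$ function. For $F\in C^j$, the
function
\[
  (1+x)^{-l}\int_{-1}^x(1+t)^{l-1}F(t)\,dt
  =\int_0^1s^{l-1}F\bigl(-1+s(1+x)\bigr)\,ds
\]
is again $C^j$, and the same holds at the other endpoint. Taking $l=2$ gives
$f'\in C^j$. Now \eqref{eq:E3} shows that $(e^w\Theta z_i')'\in C^j$, and
taking $l=1$ gives $z_i'\in C^j$. Equations \eqref{eq:E1} and \eqref{eq:E2}
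then give $w,\Theta\in C^{j+2}$. Smoothness follows by induction.
\end{proof}

\subsection{An integral identity}

Define
\begin{equation}\label{eq:E}
  E=\frac14\sum_id_i\bigl(z_i'^2-c_i^2e^{-2z_i}\bigr).
\end{equation}

\begin{proposition}\label{prop:identity}
Suppose that a metric as in Proposition~\ref{prop:smooth} and a function
$u\in C^\infty[-1,1]$ satisfy $\Ric_g+\Hess_gu=(\lambda+\nu x)g$, with
$\lambda,\nu$ constant. Then
\begin{equation}\label{eq:identity}
  (n-2)\,\nu\int_{-1}^1e^w\Theta\,dx=\int_{-1}^1e^w\Theta^2E\,u'\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Put $\Lambda=\lambda+\nu x$. Taking the divergence and the trace of the
equation gives
\[
  \tfrac12d\operatorname{Scal}+d\Delta u+\Ric(\nabla u,\cdot)=d\Lambda,
  \qquad d\operatorname{Scal}+d\Delta u=n\,d\Lambda .
\]
We eliminate the scalar curvature and substitute
$\Ric(\nabla u,\cdot)=\Lambda\,du-\frac12d|\nabla u|^2$. The result is the
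standard almost soliton identity (compare \cite{PRRS})
\begin{equation}\label{eq:bianchi}
  (\Delta_uu)'+2\Lambda u'=-(n-2)\nu .
\end{equation}
Let $p=\Theta'+\Theta w'$, so that $\Delta_uu=\Theta u''+pu'$ and
$(e^w\Theta)'=e^wp$. By \eqref{eq:E1} and \eqref{eq:E2},
\[
  p'=(\Theta''+w'\Theta')+\Theta w''=-2\Lambda-\Theta E .
\]
Hence \eqref{eq:bianchi} becomes $(\Theta u'')'+pu''=\Theta Eu'-(n-2)\nu$, or
equivalently
\[
  (e^w\Theta^2u'')'=e^w\Theta^2Eu'-(n-2)\nu\,e^w\Theta .
\]
The left side has integral zero, because $\Theta(\pm1)=0$.
\end{proof}

\section{The perturbation problem}\label{sec:perturbation}

We now regard $\eps$ as a real parameter and take $\Lambda=\lambda+\nu x$. For
$\eps=0$, the system \eqref{eq:E1}--\eqref{eq:E4} has the solution
\begin{equation}\label{eq:product}
  \Theta=1-x^2,\qquad w=0,\qquad z=\bar z,\qquad f=0,\qquad
  \lambda=1,\qquad \nu=0,
\end{equation}
which describes the product of the unit sphere with an Einstein manifold.

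\subsection{A two-parameter family of solutions}

Write $\Theta=1-x^2+h$, and let
\[
  h\in\mathcal H=\{h\in C^2:h(\pm1)=h'(\pm1)=0\},\qquad
  w\in\mathcal W=\{w\in C^2:w(0)=0\},\qquad z_i,f\in\mathcal X .
\]
The unknown is $y=(w,h,z,f,\lambda,\nu)$, with $f$ omitted in Case II. Let
$\bar y$ be the point \eqref{eq:product}.

\begin{proposition}\label{prop:family}
There is a smooth family $y(\eps,\beta)$ of solutions of
\eqref{eq:E1}--\eqref{eq:E4}, defined for $(\eps,\beta)$ near $(0,0)$, with
$y(0,0)=\bar y$. Uniformly on $[-1,1]$,
\begin{equation}\label{eq:expansion}
  z_i'=\beta+O(\eps^2+\beta^2),\qquad
  w'=O(\eps^2+\beta^2),\qquad
  c_i=\eps\hat c_i+O(\eps^2+\beta^2),
\end{equation}
where the $\hat c_i$ are constants, not all zero.
\end{proposition}

\begin{proof}
Let $\mathcal F(y,\eps)$ consist of the left sides of
\eqref{eq:E1}--\eqref{eq:E4}, viewed in $C^0$, together with the number
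$z_1'(0)$. Division by $1-x^2$ is bounded from $\mathcal H$ to $C^1$. Hence
$(h,v)\mapsto(\Theta v')'$ is smooth from $\mathcal H\times\mathcal X$ to
$C^0$, and so $\mathcal F$ is smooth. We shall solve
$\mathcal F(y,\eps)=(0,\beta)$.

The terms $q$ and $q_i$ vanish to second order at $(\bar y,0)$. Writing
variations with tildes, the derivative $\mathcal L=D_y\mathcal F(\bar y,0)$
therefore has the components
\[
  \tilde w'',\qquad
  \tilde h''-2x\tilde w'+2(\tilde\lambda+\tilde\nu x),\qquad
  D_1\tilde z-2A\tilde z+2(\tilde\lambda+\tilde\nu x)\one,\qquad
  D_2\tilde f-2\tilde f,\qquad
  \tilde z_1'(0).
\]
In the fourth component we used $r_0(\bar z)=1$. The second derivative has
index $1$ on $\mathcal W$ and index $-2$ on $\mathcal H$, while $D_1$ and $D_2$
have index $0$. There are two scalar unknowns and one scalar equation, and all
remaining terms are compact. Thus $\mathcal L$ is Fredholm of index
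$1-2+2-1=0$.

Suppose that the first four components vanish. Then $\tilde f=0$ by
Lemma~\ref{lem:legendre}, and $\tilde w'$ is constant. Consequently $\tilde h$
is a polynomial of degree at most three with two double zeros. Hence
$\tilde h=0$, $\tilde\lambda=0$ and $\tilde w'=\tilde\nu$.

Now expand $\tilde z$ in eigenvectors of $A$. The component $v$ belonging to an
eigenvalue $\mu\ne-1$ satisfies $D_1v=2\mu v$, so it vanishes by
Lemmas~\ref{lem:base} and~\ref{lem:legendre}. The component along $\one$
satisfies $(D_1+2)v=-2\tilde\nu x$. The left side is orthogonal to $x$, so
$\tilde\nu=0$ and $v$ is a multiple of $x$. The kernel of the first four
components is therefore spanned by $\tilde z=x\one$, and on this vector the
fifth component equals $1$. It follows that $\mathcal L$ is an isomorphism, and
the implicit function theorem gives $y(\eps,\beta)$.

The same calculation shows that $\partial_\beta y(0,0)$ is the variation
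$\tilde z=x\one$. The only nonzero components of
$\partial_\eps\mathcal F(\bar y,0)$ are constants, arising from \eqref{eq:E3}
and \eqref{eq:E4}. As $A$ is invertible, $\partial_\eps y(0,0)$ consists of
constant variations $\tilde z$ and $\tilde f$ alone. Taylor's theorem now gives
\eqref{eq:expansion}, with $(\hat c_1,\hat c_2)=(\tilde f,1-\tilde f)$ in
Case~I and $(\hat c_1,\hat c_2)=(1,1)$ in Case~II.
\end{proof}

\subsection{The reduced equation}

Call $\eps>0$ \emph{admissible} if it occurs in Section~\ref{sec:geometry}.
Thus $\eps=1/(4(m+1)k)$ in Case~I, while $\eps$ is arbitrary in Case~II.

\begin{corollary}\label{cor:root}
For every sufficiently small admissible $\eps$, there is a solution $(g,u)$ of
\eqref{eq:soliton} with $\lambda>0$, where $g$ is as in
Proposition~\ref{prop:smooth} and $u\in C^\infty[-1,1]$. It satisfies $u'>0$
and $z_i'>0$ on $[-1,1]$. As $\eps\to0$, we have $y\to\bar y$, and
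$z_1'/z_2'\to1$ uniformly.
\end{corollary}

\begin{proof}
Define $\sigma_0>0$ by $(n-2)\sigma_0^2=\sum_id_i\hat c_i^2e^{-2\bar z_i}$.
Consider the solutions $y(\eps,\eps\sigma)$ with
$\sigma_0/2\le\sigma\le2\sigma_0$. For small $\eps$, the function
$\Theta/(1-x^2)$ is close to $1$, so \eqref{eq:boundary} holds. The solutions
are smooth by Lemma~\ref{lem:regularity}. Define $u$ by \eqref{eq:w}. By
\eqref{eq:expansion}, uniformly in $x$ and $\sigma$,
\[
  z_i'=\eps\sigma+O(\eps^2),\qquad
  u'=\frac{n-2}2\,\eps\sigma+O(\eps^2),\qquad
  E=\frac{n-2}4\,\eps^2(\sigma^2-\sigma_0^2)+O(\eps^3).
\]
Proposition~\ref{prop:equations} allows us to apply \eqref{eq:identity}. The
integrals of $1-x^2$ and $(1-x^2)^2$ are $4/3$ and $16/15$, so
\[
  \nu=\frac{n-2}{10}\,\eps^3\sigma(\sigma^2-\sigma_0^2)+O(\eps^4).
\]
For small $\eps$, this continuous function of $\sigma$ is negative at
$\sigma_0/2$ and positive at $2\sigma_0$. Any zero between these values gives
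the required solution.
\end{proof}

\section{The manifolds and the geometry of the solitons}\label{sec:identification}

It remains to identify the manifolds in Case I and to check the three
geometric properties.

\subsection{Identification of the manifolds}

\begin{proposition}\label{prop:topology}
In Case I, $\mathcal M$ is compact and simply-connected, of dimension $2m+5$.
For $m=1$ it is diffeomorphic to $(\CP^2\#\overline{\CP}{}^2)\times S^3$.
\end{proposition}

\begin{proof}
The manifold $\mathcal M$ is the quotient of $S^3\times S^{2m+1}\times S^2$ by
a free circle action, which proves the first statement. For $m=1$, the base $B$
is diffeomorphic to $S^2\times S^3$ \cite{WangZiller}. Since $P$ is
simply-connected, its Euler class generates $H^2(B;\ZZ)$. Up to orientation,
$P$ is thus the pullback of the Hopf bundle from $S^2$. The sphere bundle
associated with the Hopf bundle is $\CP^2\#\overline{\CP}{}^2$.
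\end{proof}

\subsection{The Hessian of the potential}

From now on, $(g,u)$ is a soliton given by Corollary~\ref{cor:root}. The unit
fields $N$ and $U$ are those in the proof of
Proposition~\ref{prop:equations}.

\begin{lemma}\label{lem:hessian}
For $x$ outside a discrete subset of $(-1,1)$, the form $\Hess_gu$ is
nondegenerate, and its eigenvalue on $N$ differs from its diagonal entry on
each summand of $TB$. The eigenvalue on $N$ is not constant.
\end{lemma}

\begin{proof}
The field $N$ is an eigenvector. On a level set of $x$, the Hessian is
$\frac12\Theta u'$ times the $x$-derivative of the induced metric. Its diagonal
entries on $N$, on $U$ and on the $i$th summand are therefore
\[
  \Theta u''+\tfrac12\Theta'u',\qquad \tfrac12\Theta'u',\qquad
  \tfrac12\Theta u'z_i' .
\]
The only other entry is $\frac12\Theta^{3/2}u'f'e^{-z_0/2}$, between $U$ and
the summand $i=0$. As $x\to-1$, the first two entries tend to $u'(-1)>0$, and
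the third is asymptotic to a positive multiple of $\Theta$. Thus near $x=-1$
the Hessian is positive definite and the stated entries differ. The determinant
and the differences are analytic on $(-1,1)$, so their zeros are isolated.
Finally, the eigenvalue on $N$ tends to $-u'(1)<0$ as $x\to1$.
\end{proof}

\subsection{Geometric consequences}

As in \cite{ButtsworthWood}, analyticity lets us work at a generic orbit.
Every nonempty open set contains a smaller one on which the conclusions of
Lemma~\ref{lem:hessian} hold.

\begin{proposition}\label{prop:geometry}
For small $\eps$, the metric $g$ is non-Einstein, locally irreducible and
nowhere locally K\"ahler.
\end{proposition}

\begin{proof}
If $g$ were Einstein, then $\Hess_gu$ would be a constant multiple of $g$.
This contradicts Lemma~\ref{lem:hessian}.

Suppose that a connected open set is a nontrivial Riemannian product. We may
assume that $\Hess_gu$ is nondegenerate on it. Since
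$\Hess_gu=\lambda g-\Ric_g$ has no mixed terms, $u=u_1+u_2$ is a sum of
functions on the two factors. Neither is constant, so after shrinking the set
we may assume that $du_1$ and $du_2$ are nowhere zero. Because $u'>0$, we can
write $|\nabla u|^2=\Theta u'^2=G(u)$, with $G$ analytic on $(u(-1),u(1))$.
Differentiating
\[
  G(u_1+u_2)=|\nabla u_1|^2+|\nabla u_2|^2
\]
once along each factor shows that $G''$ vanishes on an interval. Hence $G$ is
affine. This is impossible, since $G$ is positive and tends to zero at both
ends of its domain.

In Case I the dimension is odd, so there is no local complex structure. In
Case II, suppose that $J$ is a parallel orthogonal complex structure on an open
set. It commutes with the Ricci endomorphism, and hence with the Hessian, which
is diagonal in this case. By Lemma~\ref{lem:hessian}, we have $JN=\pm U$ on a
smaller open set. There $|\nabla_XN|=|\nabla_XU|$ for all $X$. For a unit
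vector $X$ in the $i$th summand,
\[
  |\nabla_XN|=\tfrac12\sqrt\Theta\,z_i',\qquad
  |\nabla_XU|=\tfrac12\sqrt\Theta\,|\iota_X\Omega|
             =\tfrac12\sqrt\Theta\,\eps e^{-z_i}.
\]
Thus $e^{z_1}z_1'=\eps=e^{z_2}z_2'$. By Corollary~\ref{cor:root}, however, the
ratio of the two outer terms tends uniformly to $e^{\bar z_1-\bar z_2}=1/2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Corollary~\ref{cor:root} and Propositions~\ref{prop:smooth}
and~\ref{prop:geometry} prove part (ii) when applied to Case II. In Case I,
they give a smooth soliton with the three required properties for each $m\ge1$
and all large $k$. Proposition~\ref{prop:topology} identifies the manifold.
Since $\vartheta\wedge\alpha=\eps\,\eta_2\wedge\eta_1$ and $y\to\bar y$, the
volume tends to zero as $k\to\infty$, while $\lambda\to1$. The positive number
$\lambda^{n/2}\operatorname{vol}(g)$ is a homothety invariant, so infinitely
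many of these solitons are pairwise non-homothetic.
\end{proof}

\begin{remark}
After rescaling, the soliton of \cite{ButtsworthWood} solves
\eqref{eq:boundary} and \eqref{eq:E1}--\eqref{eq:E3} in Case~II, with $\eps=1$
and $\Lambda$ constant. In their notation, $\Theta=f_0^2$, $e^{z_1}=3f_1^2$ and
$e^{z_2}=6f_2^2$. Continuing our solutions to $\eps=1$ would require a priori
estimates, including a positive lower bound for $e^{z_1}$ at the singular
orbits. We have not proved such estimates, nor that their soliton lies on the
branch found here.
\end{remark}

\end{document}
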